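# Delocalization of Integer Height Functions on Recurrent Planar Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an infinite graph of bounded degree, drawn in the plane without accumulation points. Give each vertex a random integer height, according to the discrete Gaussian or the solid-on-solid model. We prove that above a temperature depending only on the degree bound, the heights delocalize if and only if $G$ is recurrent. No periodicity is assumed. On finite planar networks, the discrete Gaussian model at high temperature is shown to have the variances of the Gaussian free field, up to a factor exponentially close to $1$. The proof represents the vertices by disjoint disks and examines them at all scales.

## 1. Introduction

### 1.1. The roughening transition

Integer-valued height functions are basic models for the surface of a crystal. On $\mathbb Z^2$ they are flat at low temperature. Fröhlich and Spencer [FS] proved that at high temperature they fluctuate like the real-valued Gaussian free field (see also [KP]). Lammers [L] found a second proof of delocalization, for periodic cubic planar graphs, which was extended to other periodic graphs in [LO, AHPS, EL]. On $\mathbb Z^2$ there are also results on scaling limits [BPR], tilted surfaces [OS], and percolation disorder and non-convex interactions [DEG]. For trees, see [AB].

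Aizenman, Harel, Peled and Shapiro [AHPS] showed that the discrete Gaussian model has a critical temperature, possibly infinite, on every graph. On transient graphs it is infinite [FP, EL]. This leaves the question of which recurrent graphs have a delocalized phase. To our knowledge, the question has been open even for planar graphs of bounded degree. Some obstacles to applying the known methods to irregular graphs are discussed in [DG].

We answer it for such graphs drawn without accumulation points, using an idea of Benjamini and Schramm [BS]. They represent the vertices of a planar graph by disjoint disks. Their Lemma 2.3 rests on charging to the points of a finite set all the places and scales at which the set does not look like a single cluster. We apply such a charging to a sparse random set of sites that carries the integrality constraint. Each site costs a small probability, so a scale without an empty annulus is unlikely. Across an empty annulus, the Gaussian field is likely to forget the constraint.

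### 1.2. Height functions on planar graphs

Graphs are connected and may have multiple edges. Orient each edge $e=xy$ and give it a **potential** $U_e:\mathbb Z\to\mathbb R$. An integer-valued function $h$ on the vertices has weight
$$\exp\Big(-\sum_{e=xy}U_e(h_x-h_y)\Big).\tag{1.1}$$
On a finite graph with vertex set $V\cup\{o\}$, we set $h_o=0$ and normalize (1.1), assuming that its sum is finite. On an infinite graph, a **Gibbs measure** is a probability measure whose conditional law on each finite set, given the other heights, is proportional to (1.1). The model is **delocalized** if it has no Gibbs measure.

Call a potential **$\beta$-soft** if
$$|U(n+1)-2U(n)+U(n-1)|\le\beta\qquad\text{for all }n.$$
Examples are the discrete Gaussian potential $\beta n^2/2$ and the solid-on-solid potential $\beta|n|/2$. Neither convexity nor symmetry is required.

An infinite graph is **tame** if it is exhausted by finite sets $\Lambda$ such that merging all vertices outside $\Lambda$ into one vertex $o$ gives a planar graph. Graphs drawn in the plane so that bounded sets meet finitely many edges are tame. So are one-ended planar graphs. In both cases, take sets $\Lambda$ whose complement has no finite component.

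**Theorem 1.1.** *For every $M<\infty$ there is $\beta(M)>0$ such that every model with $\beta(M)$-soft potentials on a recurrent tame graph with degrees at most $M$ is delocalized.*

**Remarks.** On a transient graph, the discrete Gaussian and solid-on-solid models have Gibbs measures at every temperature [EL]. For these models, therefore, recurrence is also necessary.

By the recurrence theorem of [BS], Theorem 1.1 applies almost surely to every one-ended distributional limit of finite planar graphs with bounded degrees.

The bound on the degrees cannot be dropped, even when the degree of the root has an exponential tail. See Section 3.2.

Theorem 1.1 comes from a sharper statement about finite graphs. Give the edges of a graph on $V\cup\{o\}$ conductances $c_e>0$, and put
$$\mathcal E(g)=\sum_{e=xy}c_e(g_x-g_y)^2,\qquad g\in\mathbb R^V,\quad g_o=0.$$
Let $\Gamma$ be the inverse of the matrix of $\mathcal E$. Thus $\Gamma(x,x)$ is the effective resistance between $x$ and $o$. The letters $c,C$ denote positive absolute constants.

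**Theorem 1.2.** *There are absolute constants $\beta_0,c>0$ with the following property. Suppose that the network is planar and that $\sum_{e\ni x}c_e\le1$ for every $x\ne o$. Let $0<\beta\le\beta_0$, and let $h\in\mathbb Z^V$ have law proportional to $e^{-\beta\mathcal E(h)/2}$. Then for every $f\in\mathbb R^V$,*
$$(1-e^{-c/\beta})\frac{\langle f,\Gamma f\rangle}{2\beta}\ \le\ \log\mathbf E\,e^{\langle f,h\rangle}\ \le\ \frac{\langle f,\Gamma f\rangle}{2\beta}.$$

The upper bound is classical [FP]. The lower bound is the Fröhlich–Spencer estimate, now with constants independent of the network. The degree of $o$ is unrestricted, so both free and wired boundary conditions are included.

**Corollary 1.3.** *Consider a finite planar graph with unit conductances, with degrees at most $M$ except possibly at $o$, and with $\beta(M)$-soft potentials. Then for all $f$, $x$ and $n$,*
$$\operatorname{Var}\langle f,h\rangle\ge\langle f,\Gamma f\rangle,\qquad \mathbf P[h_x=n]\le C\,\Gamma(x,x)^{-1/2}.$$

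These statements are proved in Section 2. Section 3 extends Theorem 1.1 to some non-planar graphs and discusses its limits.

## 2. Delocalization

As in [BS], we first treat a configuration of disjoint disks and then reduce the general case to it. In place of the Circle Packing Theorem we use conformal uniformization, as Gill and Rohde [GR] did.

Three ingredients come from [FS]: an expansion into positive measures, spin waves with disjoint gradient supports that are constant on neutral clusters, and a final use of Jensen's inequality. Removing isolated clusters scale by scale is familiar from the work of Gács [G].

Let $\mathbb D$ be the unit disk and let $\mathcal H=H^1_0(\mathbb D)$, with $\|u\|^2=\int|\nabla u|^2$. Let $D_x=B(z_x,r_x)$, $x\in V$, be finitely many disjoint open disks in $\mathbb D$, and put $d_x=1-|z_x|$. For each $x$, let $\nu_x$ be a probability measure with bounded density, carried by $B(z_x,r_x/2)$. Define $\hat u$ and $v_x\in\mathcal H$ by
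$$\hat u(x)=\int u\,d\nu_x=\langle v_x,u\rangle,\qquad u\in\mathcal H.$$
Most of the work goes into the following statement.

**Proposition 2.1 (The disk case).** *Let $\tau$ exceed a suitable absolute constant. Let $\phi\in\mathbb R^V$ be a centered Gaussian vector whose covariance dominates, as a quadratic form, the matrix $\tau(\delta_{xy}+\langle v_x,v_y\rangle)$. Let $\Theta$ be the density of $\phi$ modulo $1$ on $(\mathbb R/\mathbb Z)^V$. If $u\in\mathcal H$ equals a constant $\sigma_x$ on each $D_x$, then*
$$\Theta(\sigma)\ge\Theta(0)\exp\big(-Ce^{-c\tau}\|u\|^2\big).$$

**Proof.** We will write $\Theta$ as a sum of positive terms, each unchanged when $\sigma$ is shifted by a constant on certain small groups of sites.

*The removal procedure.* Put $L=1000$ and $s_k=L^k$ for $k\in\mathbb Z$. A site $x$ is **eligible** at stage $k$ if $r_x\le s_k\le d_x/200$. Only finitely many stages have eligible sites.

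Start with a set $S\subset V$ of **live** sites, and run through the stages in increasing order. At each stage some **trials** are made, and each succeeds or fails. A site $x$ that is live and eligible at stage $k$ is

- **blocked** if some live $y$ satisfies $s_k<|z_y-z_x|\le100s_k$;
- **crowded** if $\sum L^{2(i-k)}>1/6$, where the sum is over successful trials $(y,i)$ with $i<k$ and $|z_y-z_x|\le100s_k$;
- **ready** if it is neither blocked nor crowded.

By a fixed rule, choose a maximal set of ready sites whose centers are more than $100s_k$ apart. For each chosen $x$ we make a trial $(x,k)$. Its **group** consists of the live sites $y$ with $|z_y-z_x|\le s_k$. By maximality, every ready site belongs to a group. At the end of the stage, the groups of the successful trials are **removed** and cease to be live.

A **history** $H$ consists of $S$ and the outcomes of all the trials. There are finitely many histories.

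*The function of a trial.* Fix a history. We define Lipschitz maps $Z_k$ of the plane, equal to the identity until the first trial, by $Z_{k+1}=F_k\circ Z_k$. For each successful trial $(x,k)$, the map $F_k$ collapses $B(z_x,10s_k)$ to $z_x$. It moves a point at distance $\rho\in[10s_k,20s_k]$ from $z_x$ radially to distance $2(\rho-10s_k)$. Elsewhere $F_k$ is the identity.

The map $F_k$ is $2$-Lipschitz and moves points by at most $10s_k$. Hence $|Z_k(z)-z|\le s_k$ for all $z$. In particular,
$$Z_k\text{ is constant on }B(z_y,9s_i)\text{ if }(y,i)\text{ is successful and }i<k.\tag{2.1}$$

Let $\chi$ be $1$ on $[0,3]$, $0$ on $[4,\infty)$, and linear in between. To the trial $(x,k)$ associate
$$a(z)=\chi\big(|Z_k(z)-z_x|/s_k\big).$$
Then $a=1$ on $B(z_x,2s_k)$ and $a=0$ outside $B(z_x,5s_k)$, so $a\in\mathcal H$. We claim the following.

**(a)** The function $\hat a$ is $1$ on the group of the trial, $0$ at all other sites live at stage $k$, and constant on each group removed earlier.

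**(b)** The functions of different trials are orthogonal in $\mathcal H$.

**(c)** $\|a\|^2\le K:=2\pi\cdot21^2$.

For (a), note that $r_y\le|z_y-z_x|$ when $y\ne x$. Thus $\nu_y$ is carried by $B(z_x,2s_k)$ if $y$ is in the group. If $y$ is any other live site, $\nu_y$ is carried by the complement of $B(z_x,50s_k)$. The last assertion follows from (2.1).

For (b), two trials of the same stage have disjoint supports. The function of a trial $(y,i)$ with $i<k$ vanishes outside $B(z_y,5s_i)$, so it suffices to show that $a$ is constant on this disk. If $y$ is live at stage $k$, the disk is either inside $B(z_x,2s_k)$ or disjoint from $B(z_x,5s_k)$. Otherwise $y$ was removed by a trial $(y',j)$ with $i\le j<k$. The disk then lies in $B(z_{y'},9s_j)$, and (2.1) applies.

For (c), let $m_k(B)=\int_B|DZ_k|^2$, using the operator norm. We show by induction on $k$ that every trial $(x,k)$ satisfies
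$$m_k\big(B(z_x,21s_k)\big)\le Ks_k^2.$$
Passing from $m_i$ to $m_{i+1}$ multiplies the density by at most $4$ on the disks $B(z_y,21s_i)$ of successful trials $(y,i)$, and changes nothing elsewhere. By induction, each such trial adds mass at most $3Ks_i^2$. Since $x$ is not crowded,
$$m_k\big(B(z_x,21s_k)\big)\le\tfrac12Ks_k^2+3K\cdot\tfrac16s_k^2=Ks_k^2.$$
As $|\nabla a|\le|DZ_k|/s_k$, this proves (c).

*The expansion.* Let
$$w_t(s)=1+2\sum_{n\ge1}e^{-2\pi^2n^2t}\cos2\pi ns$$
be the density of an $N(0,t)$ variable modulo $1$, and put $p=e^{-\tau/K}$. If $\tau$ is large, then $|w_t-1|$, $|w_t'|$ and $|w_t''|$ are at most $p/10$ for all $t\ge\tau/K$. Write $w_\tau=(1-p)+p\tilde w$. Then $|\tilde w-1|\le1/10$ and $|(\log\tilde w)''|\le1$, so
$$\tilde w(t+s)\,\tilde w(t-s)\ge\tilde w(t)^2e^{-s^2}.\tag{2.2}$$

Let $X$ be the centered Gaussian process on $\mathcal H$ whose covariance is the inner product. By assumption, we may write $\phi=\psi+\eta$ with $\psi_x=\sqrt\tau X(v_x)+\zeta_x$. Here $X,\zeta,\eta$ are independent, $\zeta$ is centered Gaussian, and the $\eta_x$ are independent $N(0,\tau)$ variables. Thus
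$$\Theta(\sigma)=\mathbf E\prod_{x\in V}w_\tau(\sigma_x-\psi_x).$$

To a trial with function $a$ associate $\xi=\sqrt\tau X(a)/\|a\|^2$. Its variance $t=\tau/\|a\|^2$ is at least $\tau/K$, by (c). Given the Gaussian variables, let the trial succeed with probability
$$(1-p)/w_t(\xi)\in[1-2p,1],$$
using an independent coin for each trial. Let $\pi_H$ be the product of the probabilities of the outcomes recorded in $H$. For fixed $S$, these products sum to $1$. Expanding each $w_\tau$ therefore gives $\Theta=\sum_H\Theta_H$, where
$$\Theta_H(\sigma)=p^{|S|}(1-p)^{|V\setminus S|}\,\mathbf E\Big[\pi_H\prod_{x\in S}\tilde w(\sigma_x-\psi_x)\Big].$$

*The symmetry.* Fix $H$, and let $a_j,\xi_j$ belong to its trials. By (b),
$$\psi=\sum_j\xi_j\hat a_j+\psi',$$
where $\psi'$ and the $\xi_j$ are all independent. They stay independent when the measure is weighted by $\pi_H$ and normalized, because $\pi_H$ is a product of functions of the individual $\xi_j$. Under this measure, $\xi_j$ is uniform modulo $1$ for every successful trial.

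List the successful trials chronologically, and let $T_1,T_2,\dots$ be their groups. Let $\mathcal K_n\subset(\mathbb R/\mathbb Z)^S$ consist of the functions that are constant on each of $T_1,\dots,T_n$ and vanish elsewhere. We claim that the sum of $\xi_j\hat a_j|_S$ over the first $n$ successful trials is uniform on $\mathcal K_n$, modulo $1$. Indeed, by (a), its last term is $\xi_j\mathbf 1_{T_n}$ plus an element of $\mathcal K_{n-1}$. That element is absorbed by the sum of the earlier terms, which is independent of $\xi_j$ and, by induction, uniform on $\mathcal K_{n-1}$.

It follows that $\Theta_H(\sigma)$ is unchanged when a constant is added to $\sigma$ on a removed group. For $x\in S$, put $\sigma^H_x=\sigma_x-\sigma_y$ if $x$ is removed by a trial centered at $y$. Put $\sigma^H_x=\sigma_x$ if $x$ is never removed. Then $\Theta_H(\pm\sigma)=\Theta_H(\pm\sigma^H)$. By (2.2) and the inequality between arithmetic and geometric means,
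$$\tfrac12\big(\Theta_H(\sigma)+\Theta_H(-\sigma)\big)\ge\Theta_H(0)\,e^{-|\sigma^H|^2/2}.$$
Let $\mathbf Q[H]=\Theta_H(0)/\Theta(0)$. Since $\Theta$ is even, summing over $H$ and using Jensen's inequality gives
$$\Theta(\sigma)\ge\Theta(0)\exp\big(-\tfrac12\mathbf E_{\mathbf Q}|\sigma^H|^2\big).\tag{2.3}$$

We need to know that the groups are small. The following estimate is proved later in this section.

**Proposition 2.2.** *If $p$ is smaller than an absolute constant, then for $x\ne y$,*
$$\mathbf Q[x\text{ is removed by a trial centered at }y]\le Cp\Big(\frac{r_xr_y}{|z_x-z_y|^2}\Big)^3,$$
$$\mathbf Q[x\in S\text{ and }x\text{ is never removed}]\le Cp\,(r_x/d_x)^3.$$

**Proof of Proposition 2.1, continued.** By (2.3) and Proposition 2.2, it suffices to show that
$$\sum_{x\ne y}\Big(\frac{r_xr_y}{|z_x-z_y|^2}\Big)^3(\sigma_x-\sigma_y)^2+\sum_x\Big(\frac{r_x}{d_x}\Big)^3\sigma_x^2\le C\|u\|^2.\tag{2.4}$$
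We have $r_x\le d_x$, and $1-|z|\le2d_x$ on $D_x$. So the second sum is controlled by Hardy's inequality,
$$\int_{\mathbb D}\frac{u^2}{(1-|z|)^2}\le4\|u\|^2.$$

For the first sum, extend $u$ by zero and let $g$ be the Hardy–Littlewood maximal function of $|\nabla u|$. Then $\int g^2\le C\|u\|^2$, and outside a null set
$$|u(z)-u(z')|\le C|z-z'|\big(g(z)+g(z')\big);$$
see [H]. If $\gamma_x$ is the mean of $g^2$ over $D_x$, it follows that
$$(\sigma_x-\sigma_y)^2\le C|z_x-z_y|^2(\gamma_x+\gamma_y).$$
Since the disks are disjoint and $r_y\le|z_x-z_y|$,
$$\sum_{y\ne x}\frac{r_x^3r_y^3}{|z_x-z_y|^4}\le Cr_x^3\int_{|z-z_x|>r_x}\frac{dz}{|z-z_x|^3}\le Cr_x^2.$$
Hence the first sum in (2.4) is at most $C\sum_xr_x^2\gamma_x\le C\|u\|^2$. $\square$

Proposition 2.2 will follow from a lemma, for which we need another description of $\mathbf Q$. Weight the law of $(X,\zeta)$ by $\prod_xw_\tau(\psi_x)/\Theta(0)$. Given these variables, put each $x$ in $S$ independently with probability $p\tilde w(\psi_x)/w_\tau(\psi_x)$, and then run the procedure with the coins described above. The resulting history has law $\mathbf Q$.

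Put $\epsilon=2p$. The description shows that $\mathbf Q[T\subset S]\le\epsilon^{|T|}$ for every $T\subset V$. It also shows that, given the history before stage $k$, any $n$ specified trials of that stage all fail with probability at most $\epsilon^n$.

Let $\theta=L^{-3}$. Let $n(x,k)$ be the number of stages before $k$ at which $x$ is eligible, and put $\omega(x,k)=\epsilon\theta^{n(x,k)}$. If $d_x\ge200s_{k-1}$, then $n(x,k)$ counts the $i<k$ with $s_i\ge r_x$. Hence
$$\omega(x,k)\le\epsilon\min\big\{1,(Lr_x/s_k)^3\big\}\qquad\text{if }d_x\ge200s_{k-1}.\tag{2.5}$$
Finally, put $A_0=1$ and $A_{m+1}=A_m\theta^{-12L^{-2m}}$, so that $A_m\le\theta^{-24}$ for all $m$.

The next lemma plays the role of [BS, Lemma 2.3]. Every eligible stage that a site survives is charged to a failed coin or to another site.

**Lemma 2.3.** *Let $\epsilon$ be smaller than a suitable absolute constant. Let $T$ be a set of sites whose centers are more than $s_k$ apart, and let $J$ be a finite set of pairs $(y,i)$ with $i<k$. The $\mathbf Q$-probability that all sites of $T$ are live at stage $k$ and all pairs in $J$ are successful trials is at most*
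$$\prod_{x\in T}\omega(x,k)\prod_{(y,i)\in J}A_{k-i}\,\omega(y,i).$$

**Proof.** If $s_k<\min_xr_x$, no trials precede stage $k$, and the claim follows from $\mathbf Q[T\subset S]\le\epsilon^{|T|}$.

Assume the lemma for $k$. Let $T,J$ satisfy its hypotheses for $k+1$, and let $\mathcal A$ be the event in question. We may assume that $\mathbf Q[\mathcal A]>0$. Put $Y=\{y:(y,k)\in J\}$. The centers of $Y$ are then more than $100s_k$ from each other and from the centers of $T$.

For $x\in T$, let $\ell(x)$ be the sum of $L^{2(i-k)}$ over the pairs $(y,i)\in J$ with $|z_y-z_x|\le200s_k$. Divide the sites of $T$ that are eligible at stage $k$ into a set $T'$, where $\ell\le1/12$, and a set $T''$, where $\ell>1/12$. The centers of $T$ are more than $1000s_k$ apart, so each pair in $J$ contributes to at most one $\ell(x)$. Hence $|T''|\le12\sum_JL^{2(i-k)}$, which gives
$$\theta^{-|T''|}\le\prod_{(y,i)\in J}\frac{A_{k+1-i}}{A_{k-i}}.\tag{2.6}$$

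Let $x\in T'$, and let $I_x$ indicate that $x$ is in the group of a failed trial of stage $k$. On $\mathcal A$, either $I_x=1$, or $x$ is blocked, or $x$ is crowded. In the last case, trials outside $J$ contribute more than $1/12$ to the crowding. Thus, on $\mathcal A$,
$$1\le I_x+\sum_y\mathbf 1\{y\text{ is live at stage }k\}+12\sum_{(y,i)\notin J}L^{2(i-k)}\mathbf 1\{(y,i)\text{ is successful}\}.\tag{2.7}$$
Both sums are restricted to $|z_y-z_x|\le100s_k$. In the first we also require $|z_y-z_x|>s_k$. In the second we require $r_y\le s_i<s_k$.

The disks of all these sites $y$ lie in $B(z_x,200s_k)$, so $\sum_yr_y^2\le(200s_k)^2$. Also $d_y\ge100s_k$, so (2.5) applies. It gives
$$\sum_y\omega(y,k)\le\epsilon L^2\sum_y\frac{r_y^2}{s_k^2}\le C\epsilon\tag{2.8}$$
and
$$\sum_{(y,i)}L^{2(i-k)}A_{k-i}\,\omega(y,i)\le\epsilon\theta^{-24}L^3\sum_y\frac{r_y^2}{s_k^2}\sum_{i:\,s_i\ge r_y}\frac{r_y}{s_i}\le C\epsilon.\tag{2.9}$$

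Multiply (2.7) over $x\in T'$ and expand the product. Then enlarge $\mathcal A$ to the event that $T\cup Y$ is live at stage $k$ and that the pairs of $J$ with $i<k$ are successful.

Consider one term of the expansion. Its factors $I_x$ refer to different trials, and all its other factors are determined before stage $k$. So each $I_x$ may be replaced by $\epsilon$ when bounding the expectation.

The centers of $T$, of $Y$, and of the sites chosen from the first sums are more than $s_k$ apart. Here we use that $\ell(x)<1$ keeps $Y$ more than $200s_k$ away from every $x\in T'$. The pairs chosen from the second sums are distinct and lie outside $J$. The induction hypothesis therefore applies to every term. Summing by means of (2.8) and (2.9), we get
$$\mathbf Q[\mathcal A]\le(C\epsilon)^{|T'|}\prod_{x\in T}\omega(x,k)\prod_{(y,i)\in J}A_{k-i}\,\omega(y,i).$$
The constant $C$ is absolute, so we may assume $C\epsilon\le\theta$. Since
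$$\prod_{x\in T}\omega(x,k+1)=\theta^{|T'|+|T''|}\prod_{x\in T}\omega(x,k),$$
inequality (2.6) completes the induction. $\square$

**Proof of Proposition 2.2.** Let $m$ be the largest integer with $s_m<|z_x-z_y|$. If $x$ is removed by a trial $(y,k)$, then $m<k$, both sites are live at stage $m$, and $d_x,d_y\ge200s_m$. Lemma 2.3 with $T=\{x,y\}$ and $J=\emptyset$, together with (2.5), gives the first bound.

For the second bound, let $m$ be the least integer with $200s_m>d_x$, and apply the lemma and (2.5) at stage $m$ to $T=\{x\}$. $\square$

**Proof of Theorem 1.2.** Assume $f\ne0$ and put $\sigma=\Gamma f/\beta$. Let $\phi$ be centered Gaussian with covariance $\Gamma/\beta$. Its density modulo $1$ is proportional to $\sum_he^{-\beta\mathcal E(h-\,\cdot\,)/2}$. Completing the square gives
$$\mathbf E\,e^{\langle f,h\rangle}=e^{\langle f,\Gamma f\rangle/(2\beta)}\,\frac{\Theta(\sigma)}{\Theta(0)}.\tag{2.10}$$
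The Fourier coefficients of $\Theta$ are positive, so $\Theta(\sigma)\le\Theta(0)$. This is the upper bound. For the lower bound we construct disks, which will depend on $\sigma$.

Draw the network with each $x\in V$ represented by a closed round disk $\Omega_x\subset\mathbb D$, these disks being disjoint, and with $\Omega_o$ the complement of $\mathbb D$. Represent each edge $e=xy$ by a **band**, that is, a smoothly embedded copy of $[0,1]\times[0,c_e]$. The bands are disjoint. The band of $e$ meets the sets $\Omega$ only in its two ends, which are attached transversally and at constant speed to arcs of $\partial\Omega_x$ and $\partial\Omega_y$. For $x\ne o$, we let the arc on $\partial\Omega_x$ subtend the angle $c_e$. There is room for this because $\sum_{e\ni x}c_e\le1$.

Let $u_0$ be a Lipschitz function on the plane that equals $\sigma_x$ on each $\Omega_x$, with $\sigma_o=0$, and is affine in the first coordinate of each band. Define a measurable Riemannian metric on $\mathbb D$ as follows:

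- on the disks $\Omega_x$, use the Euclidean metric;
- on each band, use the flat metric of its rectangle;
- on the remaining set $R$, use $|dz|^2+\lambda^2(du_0)^2$.

In this metric the Dirichlet integral of $u_0$ is
$$\mathcal E(\sigma)+\int_R\frac{|\nabla u_0|^2}{\sqrt{1+\lambda^2|\nabla u_0|^2}}\ \le\ \mathcal E(\sigma)+\frac1\lambda\int_R|\nabla u_0|.$$
Fix $\lambda$ so large that this is at most $2\mathcal E(\sigma)$.

The metric has bounded distortion. By the measurable Riemann mapping theorem [AIM], there is a quasiconformal homeomorphism $\Phi$ of $\mathbb D$ that is conformal from this metric to the Euclidean one. It preserves $H_0^1$ and Dirichlet integrals. Thus $u=u_0\circ\Phi^{-1}$ satisfies $\|u\|^2\le2\mathcal E(\sigma)$.

The map $\Phi$ is holomorphic inside each $\Omega_x$, $x\in V$. Let $\Phi_x$ be this restriction, with $\Omega_x$ rescaled to the unit disk. Put $z_x=\Phi_x(0)$ and $r_x=|\Phi_x'(0)|/4$. By Koebe's one-quarter theorem, $D_x=B(z_x,r_x)$ lies in $\Phi(\Omega_x)$. So the disks $D_x$ are disjoint, and $u=\sigma_x$ on $D_x$.

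Koebe's growth theorem gives $|\Phi_x(z)-z_x|\le4r_x|z|/(1-|z|)^2$. Hence $\Phi_x$ maps $B(0,1/10)$ into $B(z_x,r_x/2)$. Let $\nu_x$ be the image of the uniform measure on $B(0,1/10)$.

We claim that, for an absolute constant $C_1$,
$$\mathcal E(\hat g)\le C_1\|g\|^2\qquad\text{for all }g\in\mathcal H.\tag{2.11}$$
Let $g_{e,x}$ be the mean of $g\circ\Phi$ over the end of the band $e$ at $\Omega_x$. Note that $g_{e,o}=0$. By Cauchy–Schwarz, $c_e(g_{e,x}-g_{e,y})^2$ is at most the Dirichlet integral of $g\circ\Phi$ over the band. For $x\ne o$, the trace and Poincaré inequalities in a disk give
$$\sum_{e\ni x}c_e\big(g_{e,x}-\hat g(x)\big)^2\le\int_{\partial\Omega_x}\big(g\circ\Phi-\hat g(x)\big)^2\,d\alpha\le C\int_{\Omega_x}|\nabla(g\circ\Phi)|^2,$$
where $\alpha$ is the angle. Adding these estimates proves (2.11).

For $q\in\mathbb R^V$ and $g\in\mathcal H$, we now have
$$\Big\langle\sum_xq_xv_x,\,g\Big\rangle^2=\langle q,\hat g\rangle^2\le\langle q,\Gamma q\rangle\,\mathcal E(\hat g)\le C_1\langle q,\Gamma q\rangle\|g\|^2.$$
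So the matrix $\langle v_x,v_y\rangle$ is dominated by $C_1\Gamma$. The degree bound gives $\mathcal E(q)\le2|q|^2$, so the identity matrix is dominated by $2\Gamma$. Proposition 2.1 therefore applies with $\tau=1/((2+C_1)\beta)$. Since $\mathcal E(\sigma)=\langle f,\Gamma f\rangle/\beta^2$, it yields
$$\log\frac{\Theta(\sigma)}{\Theta(0)}\ge-Ce^{-c/\beta}\,\frac{\langle f,\Gamma f\rangle}{\beta^2}.$$
Together with (2.10), this proves the theorem after decreasing $c$ and $\beta_0$. $\square$

**Proof of Corollary 1.3.** Here $\mathcal E$ and $\Gamma$ refer to unit conductances. For $b\in\mathbb R^V$, let $\mu_b$ be the law on $\mathbb Z^V$ proportional to $e^{-\kappa\mathcal E(h)/2+\langle b,h\rangle}$, and let $N(b)$ be its normalizing sum. Apply Theorem 1.2 with conductances $1/M$ and $\beta=M\kappa$, and expand to second order in $f$. For a small enough $\kappa=\kappa(M)$, this gives $\operatorname{Var}_{\mu_0}\langle f,h\rangle\ge\langle f,\Gamma f\rangle$.

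The inequality of Regev and Stephens-Davidowitz [RS], valid for any positive definite quadratic form, reads
$$N(b)^2N(f)^2\le N(0)^2N(b+f)N(b-f).$$
To second order in $f$, it says that
$$\operatorname{Var}_{\mu_b}\langle f,h\rangle\ge\operatorname{Var}_{\mu_0}\langle f,h\rangle\qquad\text{for every }b.\tag{2.12}$$

Under $\mu_b$, the law of $h_x$ is log-concave [S, Section 8.2]. To see this, let $h_o$ vary and extend the weight so that it is invariant under adding constants. The extended weight is log-supermodular. The Ahlswede–Daykin inequality, applied to the events that $(h_o,h_x)$ equals $(0,n+1)$ and $(1,n)$, gives
$$\mu_b[h_x=n+1]\,\mu_b[h_x=n-1]\le\mu_b[h_x=n]^2.$$
A log-concave law on $\mathbb Z$ with largest atom $m$ has variance at most $C/m^2$. So both assertions of the corollary hold for every $\mu_b$, and hence for every mixture of these measures.

It remains to show that the model is such a mixture when $\beta$ is small in terms of $\kappa$. It suffices to write every $\beta$-soft potential in the form
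$$e^{-U(n)}=e^{-\kappa n^2/2}\int_{(0,\infty)}t^n\,d\rho(t),\qquad n\in\mathbb Z,$$
with a positive measure $\rho$. Put $m_n=e^{\kappa n^2/2-U(n)}$. By the solution of the strong Stieltjes moment problem [JTW], such a $\rho$ exists if all finite principal submatrices of $(m_{i+j+r})_{i,j\in\mathbb Z}$ are positive definite, for $r=0$ and $r=1$.

With $n=i+j+r$ and $d=i-j$, we have
$$\frac{m_{i+j+r}}{\sqrt{m_{2i+r}\,m_{2j+r}}}=e^{-\kappa d^2/2}\exp\frac{U(n+d)-2U(n)+U(n-d)}2.$$
The last exponent has absolute value at most $\beta d^2/2$. On $\ell^2(\mathbb Z)$, this matrix therefore differs from the Toeplitz matrix $(e^{-\kappa(i-j)^2/2})$ by an operator of norm at most
$$\sum_de^{-\kappa d^2/2}\big(e^{\beta d^2/2}-1\big),$$
which tends to $0$ with $\beta$. The Toeplitz matrix is bounded below by the minimum of its symbol $w_{\kappa/4\pi^2}$, which is positive. A small enough $\beta(M)$ thus gives the required positivity. $\square$

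**Proof of Theorem 1.1.** Suppose that there is a Gibbs measure, and fix a vertex $x$. Let $\Lambda\ni x$ be a set from the exhaustion in the definition of tameness, and condition on the heights outside $\Lambda$. The boundary values can be absorbed by translating the potentials of the edges leaving $\Lambda$, which preserves softness.

Corollary 1.3 then gives $\mathbf P[h_x=n]\le CR_\Lambda^{-1/2}$, where $R_\Lambda$ is the effective resistance from $x$ to the complement of $\Lambda$. By recurrence, $R_\Lambda\to\infty$. Hence $\mathbf P[h_x=n]=0$ for every $n$, which is impossible. $\square$

## 3. Concluding Remarks

### 3.1. Non-planar graphs

Let $G$ be as in Theorem 1.1, and let $G'$ be an infinite graph of bounded degree. Suppose that a map $\pi:V(G')\to V(G)$ has fibers of bounded size and sends neighbors to vertices at bounded distance. *Then all models on $G'$ with sufficiently soft potentials are delocalized.* This covers graphs roughly isometric to $G$, products of $G$ with a finite graph, and finite-range pair interactions on $G$.

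To prove this, attach each vertex $w$ of $G'$ as a leaf to $\pi(w)$. The resulting graph $G^+$ is tame and recurrent, and has bounded degree. Take $\Lambda$ from the exhaustion of $G$ and put $W=\pi^{-1}(\Lambda)$. Routing each edge of $G'$ along a short path in $G^+$ gives a constant $K'$, independent of $\Lambda$, such that
$$\mathcal E_{G'}(h|_W)+t\sum_{x\in\Lambda}h_x^2\le K'\mathcal E_{G^+}(h)$$
for all $h$ supported on $\Lambda\cup W$, once $t=t(\Lambda)>0$ is small enough.

The exponential of a nonnegative quadratic form is a mixture of exponentials of linear forms. So the discrete Gaussian model for the left side is a mixture of linearly tilted models for the right side. Its marginal on $W$ is the discrete Gaussian model on $G'$ with zero boundary values. By (2.12) and Theorem 1.2, for small $\kappa$ the variance of $h_w$ in this model tends to infinity with $\Lambda$. The remaining steps in the proofs of Corollary 1.3 and Theorem 1.1 do not use planarity.

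### 3.2. Unbounded degrees

In a finite binary tree, measure heights from the leaves, and replace each edge between heights $j-1$ and $j$ by $j$ parallel edges. The distributional limit of these graphs is planar and one-ended, and the degree of its root has an exponential tail. It is recurrent, because $\sum1/j=\infty$.

Choose independent integer increments on the edges of the underlying tree, with weights $e^{-\beta jn^2/2}$ at height $j$. By Borel–Cantelli, only finitely many are nonzero on any upward ray. Let $h_x$ be their sum along the ray from $x$. This defines a Gibbs measure for the discrete Gaussian model at every $\beta>0$. Thus the exponential-tail criterion for recurrence of Gurel-Gurevich and Nachmias [GN] does not imply delocalization.

**Problem 3.1.** Does the discrete Gaussian model on the uniform infinite planar triangulation delocalize at high temperature?

### 3.3. Excluded minors

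Theorem 1.2 fails for large boxes in $\mathbb Z^3$, where the model is massive at high temperature [GM]. On the other hand, our proof does not treat planar graphs with an arbitrary set of pinned vertices. This is why tameness is assumed in Theorem 1.1.

**Problem 3.2.** Does Theorem 1.2 hold for networks that exclude a fixed minor, with constants depending on that minor?

A positive answer would extend Theorem 1.1 to all recurrent planar graphs of bounded degree.
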